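\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}--\ }

\title{Exact zero temperature phase boundary and mixed phase\\ of finite connectivity spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\pm J$ spin glass on random regular graphs is studied at zero temperature, with a ferromagnetic bias $\rho$ and a rational magnetic field. For every connectivity $c\ge3$ we prove a min--max replica symmetric bound on the ground state energy, and we show that it is exact if and only if it is attained at a stable cavity solution. For $\rho\le1/(c-1)$ this proves the cavity criterion for the zero temperature de Almeida--Thouless line. In zero field we prove that replica symmetry holds exactly for $\rho\ge\rho_c$, where $\rho_c$ is an explicit algebraic number ($5/6$ for $c=3$, $3/4$ for $c=4$). Just below $\rho_c$ there is a mixed phase: the system is a spin glass and all its ground states are magnetized.
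\end{abstract}

Mean field theory gives spin glasses two phases whose existence in finite dimension has long been disputed. One is a glassy phase in a magnetic field, bounded by the de Almeida--Thouless (dAT) line \cite{dAT}. The other is a mixed phase, both glassy and magnetized. Krz\k{a}ka{\l}a \cite{K} located both at $T=0$ on random regular graphs with the cavity method \cite{MP}. That diagram is a prediction. It supposes that the replica symmetric (RS) solution is correct until it becomes locally unstable, and it takes the magnetization beyond that point from an ansatz. Here we give proofs, at every fixed connectivity. We first state the results and compare them with earlier work. We then prove an interpolation bound that allows a ferromagnetic bias, and show that spin configurations can realize a cavity solution only when it is stable. Finally we solve the zero field case.

\head{Mean field results}
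Fix $c=k+1\ge3$, a bias $0\le\rho<1$ and a rational field $H\ge0$. Each of $N$ spins has $c$ half-edges. These are paired uniformly at random, and each bond receives an independent sign $J$ of mean $\rho$. Let
\[
W(\sigma)=\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j+H\sum_i\sigma_i,\qquad X=\max_\sigma W(\sigma),\qquad g_N=\E X/N,
\]
so that $-X$ is the ground state energy. Changing a sign or switching two bonds changes $X$ by $O(1)$. By Azuma's inequality $X$ therefore fluctuates by $O(\sqrt N)$, here and in all the variants below.

The field $h_i$ on spin $i$ is half the difference between the maxima of $W$ with $\sigma_i=+1$ and with $\sigma_i=-1$. Write $[\,\cdot\,]$ for the projection on $[-1,1]$. The clipped field $x_i=[h_i]$ lies in the finite set $\Lambda=(\mathbb Z+H\mathbb Z)\cap[-1,1]$.

Given a law $\nu$ on $\Lambda$, take $x,x'\sim\nu$ and $J$ independent. Let $\pi$ be the law of the message $u=Jx$, and let $S_n$ be a sum of $n$ independent messages. We call $\nu$ a \emph{fixed point} if $[H+S_k]\sim\nu$. The RS functional and its min--max value are
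\begin{equation}\label{P}
\cP(\nu)=\E|H+S_c|+\frac c2\,\E\big(1-|x+Jx'|\big),\qquad
B(\mu)=\max_{|\nu|=\mu}\cP(\nu),\qquad B=\min_\mu B(\mu),
\end{equation}
where $|\nu|$ is the law of $|x|$. A fixed point is \emph{dominant} if $\cP(\nu)=B(|\nu|)$. It is \emph{stable} if the spectral radius $\lambda$ of its bug proliferation matrix \cite{RBMM,CKR}
\begin{equation}\label{M}
M\big((x,s),(x',s')\big)=k\,\Prob\big(Jx+H+S_{k-1}=x',\ Js=s'\big)
\end{equation}
is at most $1$. The indices are the pairs $(x,s)$ with $x\in\supp\pi$, $s=\pm1$ and $s\ne x$. Such a pair is a field together with a direction in which it can move inside $[-1,1]$.

To distinguish the phases we test the hypothesis behind the RS cavity method. A \emph{cavity sample} $G$ is the model with $o(N)$ half-edges set aside. Some of these carry fields from $\Lambda$, some are joined by bonds of arbitrary signs, and the others, whose number tends to infinity, dangle. The numbers and values involved are arbitrary and may be random, but their positions are uniform. Pick distinct dangling half-edges $e_0,\dots,e_{2c}$ at random, let $G+w$ be $G$ with fields $w_1,\dots,w_{2c}$ on $e_1,\dots,e_{2c}$, and put
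\[
Q_N=\E\max_{w\in\{-1,0,1\}^{2c}}\big|x_{e_0}(G+w)-x_{e_0}(G)\big|.
\]
The model is \emph{RS} if $Q_N\to0$ for some sequence of cavity samples. It is a \emph{spin glass} (SG) if $\liminf Q_N>0$ for every such sequence. The choice of sample serves to select a pure phase. In the SG phase, whatever the choice, a perturbation of energy $O(1)$ changes a positive fraction of all cavity fields with positive probability.

\begin{theorem}\label{T1}
For every $c\ge3$, $0\le\rho<1$ and rational $H\ge0$:
\begin{itemize}
\item[(a)] If some fixed point $\nu$ is stable and dominant, then $g_N\to\cP(\nu)=B$ and the model is RS. Otherwise $\limsup g_N<B$.
\item[(b)] If no fixed point is stable, the model is an SG.
\item[(c)] If $\rho\le1/k$, every fixed point is dominant. If $H$ is an integer, every fixed point with positive mean is dominant, for any $\rho$.
\end{itemize}
\end{theorem}

For $\rho\le1/k$, and in particular without bias, the model is thus RS if a stable fixed point exists and an SG otherwise. This is the dAT criterion used in \cite{K}. In zero field the answer is explicit for all $\rho$.

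\begin{theorem}\label{T2}
Let $H=0$ and $c\ge3$. There is an algebraic number $\rho_c\in(0,1)$, determined by \eqref{D} below, with the following properties.
\begin{itemize}
\item[(a)] For $\rho\ge\rho_c$ there is a unique stable fixed point $\nu_\rho$ with positive mean, the model is RS, and $g_N\to\cP(\nu_\rho)$.
\item[(b)] For $\rho<\rho_c$ the model is an SG, and $\limsup g_N<\cP(\nu)$ for every fixed point $\nu$ with nonzero mean.
\item[(c)] There is $\rho_m<\rho_c$ such that, for each $\rho>\rho_m$ and some $\gamma>0$, with probability tending to one every ground state has $|\sum_i\sigma_i|\ge\gamma N$.
\end{itemize}
The interval $(\rho_m,\rho_c)$ is therefore a mixed phase.
\end{theorem}

For $c=3$ and $c=4$ the thresholds, and the limits of $g_N$ above them, are
\[
c=3:\ \ \rho_c=\frac56,\ \ g=\frac32\Big(1-\frac{(1-\rho)(2\rho-1)^2}{\rho^3}\Big);\qquad
c=4:\ \ \rho_c=\frac34,\ \ g=6-\frac6\rho+\frac2{\rho^2}.
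\]
For every even connectivity $c=2j+2$,
\begin{equation}\label{even}
\frac1{\rho_c}=\sum_{i=0}^j\binom{2i}{i}\Big[(2j+1)\binom{2j}{j}\Big]^{-i/j}.
\end{equation}
For $c=6$, the case drawn in \cite{K}, this is $\rho_c=(6/5+2/\sqrt{30})^{-1}\approx0.639$.

These numbers were predicted. Kwon and Thouless \cite{KT} found an instability at $5/6$. Castellani, Krz\k{a}ka{\l}a and Ricci-Tersenghi \cite{CKR} derived the zero field stability matrix for all $c$, and described the mixed phase with a one-step ansatz.

The rigorous results that we know concern other settings. Carlson et al.\ \cite{CCCST} treat trees with independent boundary fields, not random graphs. For the fully connected model, the dAT line has recently been established \cite{Lop}, and so has the ferromagnetic boundary \cite{Pei}. There the bias is a Curie--Weiss term, which can be removed by fixing the magnetization \cite{Chen}; at finite connectivity this does not work. The interpolation bounds for diluted models \cite{FL} and the recent proofs of the M\'ezard--Parisi formula \cite{Pan} require a convexity that a ferromagnetic bias destroys. Closest to Theorem~\ref{T2}(a) is the work of Coja-Oghlan, Cooley, Kang and Skubch \cite{CCKS}. They prove the RS formula for the related planted bisection problem when the degree and the bias are large enough, without reaching a threshold.

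\head{A bound with ferromagnetic bias}
We prove that $\limsup g_N\le B(\mu)$ for every law $\mu$ on $\Lambda\cap[0,1]$. A biased bond is a mixture of a symmetric bond and a ferromagnetic one. We remove the symmetric bonds as in \cite{FL}. What remains is a ferromagnet in a random field, whose cavity fields concentrate by monotonicity, and its bonds can be removed adaptively. For this second stage we borrow from the adaptive interpolation of \cite{BM} and from Mourrat's use of contact points \cite{Mou}.

For a law $\nu$ on $[-1,1]$ let $f(t)=\nu(|x|>t)$ and $m(t)=\nu(x>t)-\nu(x<-t)$, as elements of $L^2(0,1)$. If $x\sim\nu$ and $x'\sim\nu'$ are independent and $J$ is an independent sign of mean $r$, then
\begin{equation}\label{quad}
2\,\E\big[\min(|x|,|x'|)\,\mathbf 1_{Jxx'<0}\big]=\langle f,f'\rangle-r\langle m,m'\rangle .
\end{equation}
Hence $\cP(\nu)=\E|H+S_c|+\frac c2(\|1-f\|^2-\rho\|m\|^2)$.

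For a system $G$ let $\nu_G$ be the empirical law of the clipped fields on its dangling half-edges, with associated functions $f_G,m_G$. Adding a field $u\in[-1,1]$ at $e$ raises $X$ by exactly
\[
\varphi_u(x_e)=|x_e+u|-|x_e|=|u|-2\min(|u|,|x_e|)\,\mathbf 1_{ux_e<0}.
\]
Adding a bond $J$ between $e$ and $e'$ raises $X$ by at most $1-2\min(|x_e|,|x_{e'}|)\mathbf 1_{Jx_ex_{e'}<0}$. Indeed, when $Jx_ex_{e'}<0$, a configuration must either violate the bond or put one of the two spins against its field.

Take $cN-\lfloor N^{4/5}\rfloor$ independent \emph{slots}. A slot is symmetric ($r=0$) with probability $1-\rho$ and ferromagnetic ($r=1$) otherwise. With probability $1/2$ it contains a bond of mean $r$, and otherwise it is empty. The contents are attached to uniformly chosen distinct half-edges. About $N^{4/5}$ half-edges dangle, except with negligible probability, and $\E X=Ng_N+O(N^{4/5})$.

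From now on $f$ is the tail function of $\mu$. We replace the content of one slot at a time by a single field of law $\tilde\nu$, with $|\tilde\nu|=\mu$. Let $G$ be the current system with that slot empty. By \eqref{quad} the replacement lowers $\E X$ by at most
\begin{equation}\label{step}
\tfrac12\,\E\Big[\|1-f\|^2-\|f_G-f\|^2+r\|m_G\|^2-2\langle\tilde m,m_G\rangle\Big]+O(N^{-4/5}).
\end{equation}

\emph{First stage.} Go through the slots in order and replace the symmetric ones, with $\tilde\nu$ symmetric. Then \eqref{step} is $\frac12\|1-f\|^2-\frac12\E\|f_G-f\|^2+o(1)$.

\emph{Second stage.} Condition on the types of the slots. For a ferromagnetic slot, draw $x\sim\E\nu_G$, couple $|x|$ monotonically with $a\sim\mu$, and let $\tilde\nu$ be the law of $\pm a$, with the sign of $x$ (plus if $x=0$). The events $\{a>t\}$ and $\{|x|>t\}$ are nested, so $|\tilde m-\E m_G|\le|f-\E f_G|$ pointwise. Thus \eqref{step} is at most
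\begin{equation}\label{step2}
\tfrac12\big(\|1-f\|^2-\|\tilde m\|^2+\E\|m_G-\E m_G\|^2\big)+o(1).
\end{equation}

We make the variance in \eqref{step2} small as follows. Put $R=\lfloor N^{3/4}\rfloor$ and $L=\lfloor N^{2/3}\rfloor$. Add $n_+$ fields $+1$ and $n_-$ fields $-1$ on random dangling half-edges, and in place of $\E X$ follow
\[
\Psi=\max_{0\le n_\pm\le6R}\Big\{\E X(n_+,n_-)-\frac{(n_+-3R)^2+(n_--3R)^2}{R}\Big\}=\E X+O(R).
\]
At each step choose $\tilde\nu$ for the system at the current maximizer. Then $\Psi$ decreases by at most \eqref{step2}, evaluated there. Since $\E X$ is $1$-Lipschitz in $n_\pm$, the maximizer has $|n_\pm-3R|\le R$. By maximality, the second difference of $\E X(G)$ in $n_+$, with step $L$, is at most $2L^2/R+4=o(L)$.

All bonds are now ferromagnetic, so $W$ is supermodular and every $x_e$ is nondecreasing in the applied fields. The first differences $\gamma_j=\E X(n_++j+1)-\E X(n_++j)$ of $G$ are means of the nondecreasing function $\varphi_1$ under the empirical law. For $|j|\le L$ they are therefore nondecreasing in $j$, up to an error $O(LN^{-4/5})$ due to the changing set of dangling half-edges. It follows that $\sum_{0\le j<L}(\gamma_j-\gamma_0)=o(L)$.

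Fix $u\in\Lambda$, $u>0$, and let $G_j$ be $G$ with $j$ further fields $u$ at random dangling half-edges. Its cavity fields lie between those of $G$ and those obtained with fields $1$ at the same places. Both $\varphi_u$ and $\varphi_1-\varphi_u$ are nondecreasing, so
\[
\sum_{j<L}\E\big|\nu_{G_j}(\varphi_u)-\nu_G(\varphi_u)\big|\le\sum_{j<L}(\gamma_j-\gamma_0)+o(L)=o(L).
\]
The difference $X(G_L)-X(G)$ equals $\sum_{j<L}\nu_{G_j}(\varphi_u)$ plus a martingale of size $O(\sqrt L)$. It is also within $O(\sqrt N)=o(L)$ of its mean. Hence $\nu_G(\varphi_u)$ concentrates. The same argument with $n_-$ applies to $u<0$. The functions $\varphi_u$ and the constants span all functions on $\Lambda$, so the variance in \eqref{step2} is $o(1)$, uniformly over the steps.

At the end only fields are left. Let $\nu$ be the average of the laws $\tilde\nu$ of the second stage, so that $|\nu|=\mu$. The average law of all the fields is, up to $o(1)$, that of $Jx$ with $x\sim\nu$. So the final value of $\E X$ is $N\E|H+S_c|+o(N)$. Summing the steps and using the convexity of $\|\tilde m\|^2$ bounds $g_N$ by $B(\mu)+o(1)$, as claimed.

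\head{Stability}
We now determine which fixed points can be realized by spin configurations. A \emph{labelling} gives each half-edge $e$ a pair $(y_e,J_e)\in\Lambda\times\{\pm1\}$. For $e$ at the spin $v$, put
\[
u_e=J_ey_e,\qquad F_v=H+\sum_{e\in v}u_e,\qquad x_e=[F_v-u_e].
\]
A bond $\{e,e'\}$ of sign $J$ between $v$ and $v'$ is \emph{consistent} if $J_e=J_{e'}=J$, $y_e=x_{e'}$ and $y_{e'}=x_e$. A configuration $\sigma$ \emph{follows} the labelling on a consistent bond if, seen from either end,
\begin{equation}\label{rules}
\sigma_vF_v\ge0,\qquad\text{and}\qquad\sigma_{v'}=J\sigma_v\ \text{ unless }\ u_e=-\sigma_v .
\end{equation}
We call $\sigma$ \emph{$(\nu,\eta)$-described} if some labelling has two properties. The empirical law of the $c$-tuples $(y_e,J_e)_{e\in v}$ is within $\eta$, in total variation, of that of $c$ independent copies of $(x,J)$ with $x\sim\nu$. And all but $\eta N$ half-edges belong to bonds on which $\sigma$ follows the labelling.

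In that case $\nu$ is within $O(\eta)$ of the law of $[H+S_k]$, because consistent bonds exchange $x$ and $y$. Moreover
\begin{equation}\label{energy}
\frac{W(\sigma)}N=\cP(\nu)+O(\eta),\qquad \frac1N\sum_v\sigma_v\ge2\,\Prob(H+S_c>0)-1-O(\eta).
\end{equation}
The inequality comes from the first rule. For the equality, write $W$ as $\sum_v\sigma_vF_v$ plus the sum over bonds of $J\sigma_v\sigma_{v'}-u_e\sigma_v-u_{e'}\sigma_{v'}$, up to $O(\eta N)$. On a satisfied bond the last expression is $1-\sigma_v(x_e+u_e)$, and $\sigma_v(x_e+u_e)\ge0$ by the first rule. On a violated bond the second rule gives $u_e=-\sigma_v=-x_e$, and the expression is $1$. In both cases it equals $1-|x_e+u_e|$.

The rules \eqref{rules} amount to a 2-SAT problem. On a consistent bond suppose $sF_v\ge0$ and $u_e\ne-s$. Then $Js\,y_e>-1$, and so
\[
Js\,F_{v'}\ge s(u_e+x_e)\ge0,
\]
with the last inequality strict if $F_v\ne0$. Set $\sigma_v=\sgn F_v$ wherever $F_v\ne0$. The only remaining conditions are on bonds between \emph{free} spins, those with $F_v=0$. There $x_e=-u_e$, and the conditions are the implications
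\begin{equation}\label{imp}
\sigma_v=s\ \Longrightarrow\ \sigma_{v'}=Js\qquad\text{for }s\ne x_e .
\end{equation}
The contrapositive of each is the implication of the same form seen from $v'$.

A fixed point $\nu$ defines a consistently labelled random $c$-regular tree. The root has independent labels. The neighbor across $e$ has the label $(x_e,J_e)$ on the returning half-edge, and $k$ independent labels conditioned to produce the outgoing field $y_e$.

On this tree the non-backtracking chains of implications form a branching process with types $(x_e,s)$. Given $u_e=-x$, the sign $J_e$ equals $J$ with probability $\Prob(J)\nu(-Jx)/\pi(-x)$. The neighbor is then free, with outgoing field $x'$ on a given further half-edge, with probability $\pi(-x')\Prob(Jx+H+S_{k-1}=x')/\nu(-Jx)$. So the mean matrix is $M((x,s),(x',s'))\,\pi(-x')/\pi(-x)$, which is conjugate to $M$.

\begin{lemma}\label{L1}
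If $\nu$ is a stable fixed point and $\eta>0$, a $(\nu,\eta)$-described configuration exists with probability tending to one. In particular $\liminf g_N\ge\cP(\nu)$.
\end{lemma}

\begin{proof}
The set $\supp\pi$ is symmetric. Its largest element $a$ satisfies $[H+ka]\le a$, so either $a=1$ or $a=H=0$. In the second case $\lambda=k>1$. Hence $\pm1\in\supp\pi$. Let $t\in\supp(H+S_{k-1})$, and let $x$ and $x+t$ both lie in $[-1,1]$. If $x\in\supp\pi$ then $x+t\in\supp\pi$, by the fixed point equation. The converse also holds, since $-x=-(x+t)+t$.

Compose $n$ independent maps $y\mapsto[Jy+H+S_{k-1}]$. If the result is not constant on $[-1,1]$, there is a maximal interval on which no clipping occurs. The orbit of its left endpoint meets $\pm1$, so by the above it lies entirely in $\supp\pi$. With its direction, this orbit is a path of length $n$ for $M$. The composition is therefore non-constant with probability $O(k^{-n}\|M^n\|)$.

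Cut each bond with probability $\varepsilon$. Give all half-edges independent values $y_e\sim\nu$, and iterate $y_e\leftarrow x_{e'}$ on the uncut bonds. Where the graph is a tree, the labels at a spin remain independent with the right law. The values of $y_e$ at times $n$ and $n+1$ are the same function of two independent families of $\nu$-distributed inputs at distance $n$. Exchanging these inputs one at a time shows that the two values differ with probability $O((1-\varepsilon)^n\|M^n\|)$. This tends to $0$ because $\lambda\le1$.\footnote{In the language of \cite{AB}, the recursion with cuts is endogenous.} As $N\to\infty$ and then $n\to\infty$, the labelled graph thus converges locally to the labelled tree with independent cuts. On that tree the implication process is subcritical.

Take $\ell$ large. Discard the cut bonds and the inconsistent bonds. Discard also all bonds at spins that start a chain of length $\ell$ through the other bonds, or that have a cycle in their neighborhood of radius $\ell$. For $\ell$ and $n$ large this removes a fraction $O(\varepsilon)$ of the bonds. In what remains no literal implies its negation, since a shortest such chain would be a closed non-backtracking walk of length less than $\ell$. A 2-SAT formula with this property is satisfiable \cite{APT}. Take $\varepsilon$ small and use \eqref{energy}.
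\end{proof}

\begin{lemma}\label{L2}
If $\nu$ is an unstable fixed point, there is $\eta>0$ such that, in any sequence of cavity samples, with probability tending to one no configuration is $(\nu,\eta)$-described.
\end{lemma}

\begin{proof}
We begin with a count of the kind used in \cite{BS}. Let $\mathcal S_\nu$ and $\mathcal S_J$ be the entropies of $x$ and $J$. Count the half-edges set aside among the exceptional ones, and write $o_\eta$ for quantities that vanish with $\eta$. There are at most $\exp[cN(\mathcal S_\nu+\mathcal S_J)+o_\eta N]$ choices for the labelling and the exceptional set.

For a given choice, the types $(x_e,y_e,J_e)$ have empirical entropy $2\mathcal S_\nu+\mathcal S_J+o_\eta$. A consistent bond joins the type $(x,y,J)$ to the type $(y,x,J)$. By Stirling's formula, the pairing does this for all non-exceptional half-edges with probability at most $\exp[-\frac{cN}2(2\mathcal S_\nu+\mathcal S_J)+o_\eta N]$. The signs agree with the labels with probability $\exp[-\frac{cN}2\mathcal S_J+o_\eta N]$. The expected number of consistent choices is therefore at most $e^{o_\eta N}$.

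Given that a choice is consistent, the graph is a uniform matching between corresponding types. As $N\to\infty$ and $\eta\to0$ it converges locally to the labelled tree. It suffices to show that in this graph \eqref{rules} can be satisfied with probability at most $e^{-\gamma N}$, for some $\gamma>0$ independent of small $\eta$.

Choose an irreducible class of $M$ with spectral radius $\lambda>1$, and a transition $(x,s)\to(x_0,s_0)=(Jx+t,Js)$ inside it. With positive probability the root of the tree is free and has two half-edges with outgoing fields $x_0$ and $-Jx$. The value $s_0$ of its spin then starts a chain of type $(x_0,s_0)$. The value $-s_0$ starts a chain of type $(-Jx,-s_0)$, which can have a child of type $(x_0,s_0)$ through a negative bond. So both values lead into the supercritical class.

Call a half-edge \emph{special} if its type is $(x_0,x_0,-1)$. This type has positive frequency, and special half-edges are paired among themselves. Since $x_0\ne s_0$, rule \eqref{rules} forbids the value $s_0$ at both ends of a special bond.

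Choose $\lambda_1<\lambda<\lambda_2$ with $\lambda_2^2<\lambda_1^3$. Cut each bond with a probability $\varepsilon$ such that $(1-\varepsilon)\lambda>\lambda_1$. A value of a free spin \emph{reaches} a cut special half-edge if it implies the value $s_0$ there through at most $\ell$ uncut bonds. Call a free spin \emph{good} if each of its two values reaches at least $K=\lambda_1^\ell$ such half-edges.

In an irreducible supercritical branching process with bounded offspring, every type grows at the rate of the spectral radius with positive probability \cite{KS}. So for all large $\ell$ the root is good with probability at least some $p>0$ independent of $\ell$. By contraposition, the number of spins that can reach a given half-edge is bounded by the size of $c$ implication processes up to generation $\ell$. Its second moment is $O(\lambda_2^{2\ell})$.

Fix $\ell$ large and $\delta$ such that $K^2\delta$ is large and $\delta\lambda_2^{2\ell}/K$ is small. This is possible because $\lambda_2^2<\lambda_1^3$. Mark each spin with probability $\delta$. For small $\eta$, local convergence and Azuma's inequality give the following, except with a probability that is exponentially small uniformly in $\eta$:
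\begin{itemize}
\item at most $2\delta N$ spins are marked, and at least $\frac34p\delta N$ of them are good;
\item the number of pairs of marked spins that can reach a common half-edge, counted once for each such half-edge, is $O(\delta^2\lambda_2^{2\ell}N)\le\frac14pK\delta N$.
\end{itemize}
By inclusion and exclusion, every assignment of the marked spins then forces the value $s_0$ on at least $\frac12pK\delta N$ cut special half-edges. Given the uncut bonds, the cut special half-edges are matched uniformly. They avoid pairing two forced ones with probability at most $\exp[-(pK\delta)^2N/32c]$. Since $K^2\delta$ is large, the sum over the at most $2^{2\delta N}$ assignments is exponentially small.
\end{proof}

\head{The dAT line}
Two more lemmas connect the energy, the order parameter $Q_N$ and the labellings. For later use we allow $W$ to be replaced by $W-\kappa|\sum_i\sigma_i|$ with $0\le\kappa\le1$. We write $g_N(\kappa)$ for the corresponding value of $g_N$.

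\begin{lemma}\label{L3}
Suppose $g_N(\kappa)\ge B(\mu)-o(1)$ along a sequence of $N$. Then there are $\eta_N\to0$ such that, for any penalties $\kappa_N\le\kappa$, there are cavity samples $G$ with $O(\sqrt{\eta_N}N)$ half-edges set aside, $Q_N\to0$ and $\E\|f_G-f\|\to0$.
\end{lemma}

\begin{proof}
The first stage of the interpolation remains valid with the penalty, which we drop before the second stage. It also remains valid after adding a list $w$ of at most $2c$ fields from $\Lambda$ on random dangling half-edges. Let $G_\ell$ be the system on arrival at slot $\ell$, with that slot empty. Keeping the negative terms of the first stage gives
\[
\sum_w\sum_\ell\E\|f_{G_\ell+w}-f\|^2\le\eta_NN
\]
for some $\eta_N\to0$ independent of $\kappa_N$. We may take $\eta_N\ge N^{-1/5}$. For some $\ell\le\sqrt{\eta_N}N$, the cavity sample $G=G_\ell$ therefore has $\E\|f_{G+w}-f\|\to0$ for all these lists.

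Let $G'=G+w$ with fewer than $2c$ added fields, and apply one more field $u$ at a random dangling half-edge $e'$. As $u$ moves away from $-h_{e'}$ in either direction, one configuration remains a ground state and none of its excitation energies decreases. So each $x_e(u)$ keeps its sign and grows in modulus. With $u_*=-x_{e'}$ this gives, for $|u|\le1$,
\[
|x_e(u)-x_e(u_*)|=|x_e(u)|-|x_e(u_*)|.
\]
For each $u\in\Lambda$ the average of $|x_e(u)|$ over $e$ is $\int f_{G'+u}$, which tends to $\int f$. The same holds for $u_*$, because $x_e$ is $1$-Lipschitz in $u$ and the mean distance from $u_*$ to $\Lambda$ is at most $\E\|f_{G'}-f\|+o(1)$. Hence $\E|x_e(u)-x_e(0)|\to0$ for $u\in\Lambda$. Adding the $2c$ fields one at a time gives $Q_N\to0$.
\end{proof}

\begin{lemma}\label{L4}
Let $G$ be cavity samples with $Q_N\to0$. A penalty $\kappa_N\to0$ is allowed, provided the mean distance of the cavity fields from $\Lambda$ tends to zero. Form $G^+$ by joining two new spins to $2c$ random dangling half-edges with independent signs of mean $\rho$. Let $\nu^+$ be $\nu_{G^+}$ rounded to $\Lambda$. Then $\nu^+-\nu_G\to0$ weakly in probability, and with probability tending to one every ground state of $G^+$ is $(\nu^+,o(1))$-described. Every limit law of $\nu^+$ is supported on stable fixed points.
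\end{lemma}

\begin{proof}
The system $G^+$ is again a cavity sample. Up to an event of vanishing probability, the new spins are two uniformly chosen spins of it. Label each half-edge of a bond with the sign of the bond and with the clipped field at the other end when that bond is removed, rounded to $\Lambda$.

Below, $o(1)$ is meant in probability. Let $x_1,\dots,x_{2c}$ be the clipped fields in $G$ at the chosen half-edges. Given $G$ they are asymptotically independent with law $\nu_G$. Once their values are fixed, the new spins act on $G$ as fields $w_l=\pm1$. Any field in $G^+$ on an old spin lies between the smallest and the largest of its values in the systems $G+w$, up to $O(\kappa_N)$. The same is true when a new bond is removed. Since $Q_N\to0$, we get $\nu^+=\nu_G+o(1)$, and the incoming labels at the new spins are $x_l+o(1)$.

Adding the fields one at a time also gives $X(G+w)=X(G)+\sum_l\varphi_{w_l}(x_l)+o(1)$. Now $\varphi_{Js}(x)=1-|x|+sJx$. So the field on a new spin $v$ is $F_v+o(1)$, and it is $F_v-u_e+o(1)$ when the bond at $e$ is removed. This gives consistency and the first rule in \eqref{rules}.

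Fix $\sigma_v=s$, and the other new spin arbitrarily. The neighbor across $e$ then has the field $h+Js+o(1)$, where $[h]=y_e+o(1)$. If $u_e\ne-s$, this field has the sign $Js$, with a margin given by the spacing of $\Lambda$. This gives the second rule.

Thus a uniformly chosen spin has these properties, for all ground states at once, with probability tending to one. Hence all but $o(N)$ spins have them. The labels at the two new spins are asymptotically independent given $\nu^+$, with the required law. By Chebyshev's inequality the empirical law of the labels is $o(1)$-close to that law.

Finally, let $\nu$ be a law that is not a stable fixed point. By Lemma~\ref{L2}, or by the remark before \eqref{energy}, $\nu^+$ avoids a neighborhood of $\nu$ with probability tending to one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Part (b) follows from Lemma~\ref{L4}, applied along subsequences. If $\nu$ is stable and dominant, Lemma~\ref{L1} and the interpolation bound give
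\[
B\le B(|\nu|)=\cP(\nu)\le\liminf g_N\le\limsup g_N\le B,
\]
and Lemma~\ref{L3} shows that the model is RS. Conversely, suppose $g_N\to B=B(\mu)$ along a subsequence. Lemmas~\ref{L3} and~\ref{L4} give a limit law of $\nu^+$ supported on stable fixed points with $|\nu|=\mu$. By \eqref{energy} and the concentration of $X$, almost all of them have $\cP(\nu)=B(\mu)$, so they are dominant. This proves (a).

For (c), put $h=H+S_k$. The gradient of $\cP$ at $\nu$ is the function $x\mapsto c\,\E(|h+Jx|-|x'+Jx|)$. At a fixed point we may take $x'=[h]$, and the function is constant. So fixed points are critical points.

Let $\alpha=\E\cos\tau x$ and $\beta=\E\sin\tau x$. From $|z|=\frac2\pi\int_0^\infty(1-\cos\tau z)\tau^{-2}d\tau$ we get
\[
\cP(\nu)=\frac c2+\frac2\pi\int_0^\infty\Big\{1-\operatorname{Re}\big[e^{i\tau H}(\alpha+i\rho\beta)^c\big]-\frac c2\big(1-\alpha^2+\rho\beta^2\big)\Big\}\frac{d\tau}{\tau^2}.
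\]
Fixing $|\nu|$ fixes $\alpha$. The second derivative in $\beta$ of the expression in braces is at most $c\rho(k\rho-1)$. For $\rho\le1/k$ the functional is thus concave at fixed $|\nu|$, and its critical points are maxima.

For integer $H$ we have $\Lambda=\{-1,0,1\}$, and at fixed $|\nu|$ the only parameter is the mean $m$ of $\nu$. Let $\psi(\rho m)=\E\sgn(H+S_k)$. Then
\[
\frac{d\cP}{dm}=c\rho\,\big(\psi(\rho m)-m\big).
\]
Since $H\ge0$ we have $\psi(t)+\psi(-t)\ge0$. Hence $\psi(0)\ge0$, and $\cP(-m)\le\cP(m)$ for $m\ge0$.

Moreover $\psi$ is concave on the positive axis. To see this, condition on the number $n$ of nonzero messages, and let $q\ge1/2$ be the probability that such a message is $+1$. Then $\psi+1=\Prob(H+S_k>0)+\Prob(H+S_k\ge0)$ is a sum of two binomial tails. Each is constant or has a derivative proportional to $q^{j-1}(1-q)^{n-j}$, and $j-1\le n-j$ unless $H=0$ and $n$ is even. Such a derivative decreases for $q\ge1/2$. In the remaining case, with $n\ge2$, the expected sign is the same as for $n-1$ messages.

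So if $\psi(\rho m)-m$ vanishes at some $m>0$, it is nonnegative on $[0,m]$ and nonpositive beyond. That value of $m$ maximizes $\cP$.
\end{proof}

As an example, we compute a point of the dAT line for $c=6$ at $H=2$. Put $p_0=\Prob(2+S_4=0)$. The row sums of $M$ give $\lambda\ge5p_0$. Suppose that $z=\nu(0)=\Prob(2+S_5=0)$ is positive. By parity this event needs a zero message, and it can occur with three. So $z<5zp_0$, and $\nu$ is unstable.

If $z=0$, put $b=\pi(-1)$. The fixed point equation is $1-2b=\rho(1-10b^4+8b^5)$, and $\lambda=20b^3(1-b)$. Let $b_0\approx0.4495$ be the root of $\lambda=1$ in $(0,1/2)$, and let
\[
\rho_*=\frac{1-2b_0}{1-10b_0^4+8b_0^5}\approx0.137 .
\]
For $\rho\ge\rho_*$ there is a solution $b\le b_0$, which is stable and has positive mean, so the model is RS. For $\rho<\rho_*$ every solution has $|1-2b|\le\rho<1-2b_0$, hence $\lambda>1$, and the model is an SG.

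\head{Zero field results}
Let $H=0$, and let $a,z,b$ be the probabilities of $u=1,0,-1$. By symmetry take $a\ge b$. Put $\omega=2\sqrt{ab}$ and $p_j=\Prob(S_{k-1}=j)$. With $\langle\cdot\rangle$ now denoting the average over a uniform angle $\theta$, define
\begin{gather*}
Z_n=\Prob(S_n=0)=\big\langle(z+\omega\cos\theta)^n\big\rangle,\qquad \Gamma=\sum_{n=0}^{k-1}Z_n,\\
Y=\sqrt{p_1p_{-1}}=\big\langle\cos\theta\,(z+\omega\cos\theta)^{k-1}\big\rangle,\qquad
A=p_0+\frac{p_1+p_{-1}}2=p_0+\frac{(1-z)Y}{\omega}.
\end{gather*}
The quantities $Z_n$ and $Y/\omega$ are polynomials in $(z,\omega)$ with nonnegative coefficients.

Since $a\Prob(S_n=-1)=b\Prob(S_n=1)$, we have $\E\sgn S_{n+1}-\E\sgn S_n=(a-b)Z_n$. Therefore $\E\sgn S_k=(a-b)\Gamma$. The derivative of the left side in $a-b$, at fixed $z$, is $kA$. So $kA=\Gamma$ when $a=b$. The fixed point equations become
\[
z=Z_k,\qquad\text{and}\qquad a=b\ \text{ or }\ \rho\,\Gamma=1 .
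\]
Merging the index $(0,+)$ with $(1,-)$, and $(0,-)$ with $(-1,+)$, shows that $\lambda$ is the larger eigenvalue of the matrix found in \cite{CKR},
\[
\bar M=\frac k2\begin{pmatrix}1+\rho&1-\rho\\1-\rho&1+\rho\end{pmatrix}\begin{pmatrix}p_0&p_{-1}\\p_1&p_0\end{pmatrix}.
\]
At a fixed point with $a=b$ we get $\lambda=kA=\Gamma>1$, so only magnetized fixed points can be stable.

The row sums give $\lambda\ge kp_0$. When $kp_0\le1$, the other eigenvalue is $\det\bar M/\lambda\le\rho kp_0<1$. A magnetized fixed point is therefore stable exactly when
\begin{equation}\label{D}
kp_0\le1\qquad\text{and}\qquad D:=\Gamma\det(I-\bar M)=(1-kp_0)^2-k^2Y^2-(\Gamma-1)(kA-1)\ge0 .
\end{equation}

The polynomial $Z_k$ is strictly convex in $z\ge0$, with derivative $kp_0$. So stability forces $z$ to be the smallest root $z(\omega)$ of $z=Z_k$. Follow this root from $\omega=0$ up to the first value $\bar\omega$ at which $kp_0=1$ or $z+\omega=1$. Along this branch $z$, $p_0$ and $Y$ are continuous and nondecreasing, and $\rho=1/\Gamma$ decreases strictly from $1$. Beyond $\bar\omega$ there is no stable fixed point.

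If $k$ is odd, then $z=Y=0$ and $D=(1-kp_0)(\Gamma-kp_0)$. The branch is stable until $kp_0=1$. This happens at some $\omega_c<1$, because $kp_0=\Gamma>1$ at $\omega=1$. Solving $kp_0=1$ gives \eqref{even}.

If $k$ is even, an integration by parts gives
\[
Y/\omega=(k-1)\big\langle\sin^2\theta\,(z+\omega\cos\theta)^{k-2}\big\rangle\le(k-1)Z_{k-2}=\partial_zp_0 .
\]
So $A$ is nondecreasing in both $z$ and $\omega$. As long as $kA\le1$ we have $1-kp_0\ge k(1-z)Y/\omega>kY$, hence $D>0$. Once $kA>1$, $D$ decreases strictly. At $\bar\omega$ it is negative. This is clear if $kp_0=1$, and if $z+\omega=1$ then $D=(1-kp_0)^2-(\Gamma-kp_0)^2-(\Gamma-1)^2<0$. So $D$ has a single zero $\omega_c$, and the branch is stable exactly up to it. For $k=2$ one finds $\rho=1/(1+z)$ and $D=(1-z)(1-5z)$.

In both cases put $\rho_c=1/\Gamma(\omega_c)$. For $\rho\ge\rho_c$ there is exactly one stable fixed point, up to a global flip, and for $\rho<\rho_c$ there is none. Parts (a) and (b) of Theorem~\ref{T2} now follow from Theorem~\ref{T1}. The formulas for $c=3,4$ follow from \eqref{P} and $\E|S_{n+1}|-\E|S_n|=(1-z)Z_n+(a-b)\E\sgn S_n$.

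For the mixed phase we first check that, at $\nu_\rho$,
\begin{equation}\label{half}
\Prob(S_c\le0)<1/2 .
\end{equation}
Let $\phi=z+\omega<1$. Use primes for the symmetric walk with step probabilities $(\omega/2\phi,\,z/\phi,\,\omega/2\phi)$, so that $\Prob(S_n=j)=\phi^n(a/b)^{j/2}\,\Prob(S_n'=j)$. Condition \eqref{D} implies $k(p_0+Y)\le1$, since otherwise $kA>1$ and $D<0$. This reads $\phi^{k-1}kA'=\phi^{k-1}\Gamma'\le1$. For $k\ge3$ we have $\Gamma'\ge1+Z_2'\ge1+Z_c'$, and so
\[
\Prob(S_c\le0)\le\phi^c(1+Z_c')/2\le\phi^2/2<1/2 .
\]
For $k=2$ we have $z\le1/5$ and $\omega^2=2z(1-z)\le8/25$. Then $\phi<0.77$ and $\Prob(S_3\le0)\le\phi^3<1/2$.

We claim that, for $\rho\ge\rho_c$,
\begin{equation}\label{gap}
\liminf_N\big(g_N-g_N(1)\big)>0 .
\end{equation}
Otherwise $g_N(1)\to\cP(\nu_\rho)=B(|\nu_\rho|)$ along a subsequence. Apply Lemma~\ref{L3}, enlarging $\eta_N$ so that $\eta_N\ge g_N-g_N(1)$, and take $\kappa_N=\eta_N^{1/4}$. Let $\sigma$ be a ground state of the penalized system $G^+$. This system differs from the original model in $O(\sqrt{\eta_N}N)$ half-edges, so
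\[
\kappa_N\,\E\Big|\sum_i\sigma_i\Big|\le\E\Big[\max_{\sigma'}W(\sigma')-\max_{\sigma'}\Big(W(\sigma')-\Big|\sum_i\sigma_i'\Big|\Big)\Big]=O(\sqrt{\eta_N}N).
\]
The magnetization of $\sigma$ thus tends to zero. But by Lemma~\ref{L4}, $\sigma$ is described by $\nu_\rho$ or by its mirror image. By \eqref{energy} and \eqref{half} its magnetization stays away from zero. This contradiction proves \eqref{gap}.

Both $g_N$ and $g_N(1)$ are Lipschitz in $\rho$, uniformly in $N$. So \eqref{gap} extends to all $\rho>\rho_m$, for some $\rho_m<\rho_c$. Every ground state of the original model satisfies
\[
\Big|\sum_i\sigma_i\Big|\ge\max_{\sigma'}W(\sigma')-\max_{\sigma'}\Big(W(\sigma')-\Big|\sum_i\sigma_i'\Big|\Big).
\]
The right side is concentrated around $N(g_N-g_N(1))$. This proves Theorem~\ref{T2}(c).

\head{Conclusion}
The two main features of the mean field diagram of \cite{K} hold at every fixed connectivity. There is a glassy phase wherever the cavity equations have no stable solution, and in zero field it overlaps with the magnetized phase. The RS region is determined exactly in zero field for all biases, and at all rational fields for $\rho\le1/(c-1)$.

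Some questions remain. For non-integer $H$ and larger bias, dominance is a finite algebraic condition that we have not verified in general. We have not treated irrational fields, nor checked the numerical value $H_c\approx2.45$ reported in \cite{K} for $c=6$, $\rho=0$. The proof of the mixed phase does not locate its lower end. Nothing here bears on the three-dimensional model.

\end{document}
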